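\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title{Anosov Diffeomorphisms with Prescribed Lyapunov Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Lyapunov spectra of volume-preserving Anosov diffeomorphisms in a given homotopy class on the torus. The metric entropy cannot exceed the entropy of the linear model, and Bochi, Katok and Rodriguez Hertz asked whether there is any other restriction. We prove, in every dimension and every class, that each simple spectrum of the correct index satisfying the strict entropy inequality is realized by a $C^\infty$ diffeomorphism.

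For repeated exponents we find an arithmetic obstruction. It disproves the weak flexibility conjecture for Anosov diffeomorphisms in every dimension $d\geq3$.

On the three-dimensional torus, we determine the set of spectra in each homotopy class exactly.
\end{abstract}

\tableofcontents

\section{Introduction}

\qquad Entropies and Lyapunov exponents obey a few general relations, such as the variational principle and Pesin's formula. Katok's \emph{flexibility program} predicts that these invariants are otherwise arbitrary. For uniformly hyperbolic systems that preserve volume, the prediction leads to the following question:
\begin{quote}
\itshape
Is the entropy inequality the only restriction on the Lyapunov spectrum of an Anosov diffeomorphism in a given homotopy class?
\end{quote}

One part of the program fixes the map and varies the invariant measure. For hyperbolic systems, Hou and Tian \cite{HT} realize prescribed entropies and Birkhoff averages along analytic paths of ergodic measures, and they also treat center exponents of certain partially hyperbolic maps. For general diffeomorphisms, Lin and Tian \cite{LT} showed that even intermediate entropies can be missing. The other part of the program fixes the measure and varies the map. It was set out by Bochi, Katok and Rodriguez Hertz \cite{BKRH}, and it is the subject of this paper.

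Let $m$ be Lebesgue measure on $\T^d=\R^d/\Z^d$. A diffeomorphism preserving $m$ is called \emph{conservative}. A conservative $C^2$ Anosov diffeomorphism $f$ is ergodic, and we write
$$
\lambda(f)=(\lambda_1(f),\ldots,\lambda_d(f)),\qquad \lambda_1(f)\geq\cdots\geq\lambda_d(f),
$$
for its Lyapunov spectrum. The spectrum is \emph{simple} if its entries are distinct. For a vector $\xi$, put $S_k(\xi)=\xi_1+\cdots+\xi_k$. The map $f$ is homotopic and topologically conjugate to a hyperbolic automorphism $L\in GL(d,\Z)$, its \emph{linear part}. If $L$ has $u$ positive exponents, then $\xi=\lambda(f)$ satisfies
\begin{equation}\label{eq-necessary}
\xi_u>0>\xi_{u+1},\qquad S_d(\xi)=0,\qquad S_u(\xi)\leq S_u(\lambda(L)).
\end{equation}
The last condition says that $h_m(f)\leq h_{\rm top}(f)$. Problem 1.3 of \cite{BKRH}, the strong flexibility problem for Anosov diffeomorphisms, asks whether every ordered vector satisfying \eqref{eq-necessary} is realized in the homotopy class of $L$. Conjecture 1.4 of \cite{BKRH}, the weak version, asserts that every ordered list of nonzero numbers with zero sum is realized in some homotopy class.

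Hu, Jiang and Jiang \cite{HJJ} showed that the entropy can be made arbitrarily small. When $\lambda(L)$ is simple, \cite[Theorem 1.5]{BKRH} realizes the simple vectors in \eqref{eq-necessary} for which $S_k(\xi)<S_k(\lambda(L))$ holds for \emph{all} $1\leq k<d$. Those examples have a dominated splitting into lines, and on $\T^3$ such a splitting forces $S_k(\xi)\leq S_k(\lambda(L))$ for all $k$ \cite[Theorem 1.7]{BKRH}. Carrasco and Saghin \cite{CS} broke the splitting and found, for suitable $L$, Anosov diffeomorphisms of $\T^3$ with $\lambda_1(f)>\lambda_1(L)$.

Our first result realizes the whole interior of the region \eqref{eq-necessary}, for every $L$.

\begin{theoremalph}\label{thm-flex}
Let $L\in GL(d,\Z)$ be hyperbolic, with $u$ positive exponents. Suppose that
$$
\xi_1>\cdots>\xi_u>0>\xi_{u+1}>\cdots>\xi_d,\qquad S_d(\xi)=0,\qquad S_u(\xi)<S_u(\lambda(L)).
$$
Then there is a conservative $C^\infty$ Anosov diffeomorphism $f$ of $\T^d$ such that
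\begin{enumerate}
\item $\lambda(f)=\xi$;
\item $f$ is joined to $L$ by a path of conservative $C^\infty$ Anosov diffeomorphisms.
\end{enumerate}
\end{theoremalph}

For example, the top exponent can carry almost all of the topological entropy, even if $L$ is conformal on its unstable space. On the boundary of the region there is a restriction of a different kind.

\begin{theoremalph}\label{thm-rigid}
Let $d\geq3$, and let $f$ be a conservative $C^2$ Anosov diffeomorphism of $\T^d$ with linear part $L$. If $\lambda_2(f)=\cdots=\lambda_d(f)$, then this number is the mean of a nonempty proper sublist of $\lambda_2(L),\ldots,\lambda_d(L)$. In particular, $e^{\lambda_2(f)}$ is algebraic, and no conservative $C^2$ Anosov diffeomorphism of $\T^d$ has spectrum $(d-1,-1,\ldots,-1)$.
\end{theoremalph}

Thus \cite[Conjecture 1.4]{BKRH} is false in every dimension $d\geq3$. In dimension three we obtain a complete answer to the strong flexibility problem. Passing to inverses, we may assume that $u=1$.

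\begin{theoremalph}\label{thm-three}
Let $L\in GL(3,\Z)$ have exponents $\lambda_1>0>\lambda_2\geq\lambda_3$. The set of Lyapunov spectra of conservative $C^\infty$ Anosov diffeomorphisms homotopic to $L$ is
$$
\{\xi:\ \lambda_1\geq\xi_1>0>\xi_2>\xi_3,\ S_3(\xi)=0\}\ \cup\ \{(-2\lambda_2,\lambda_2,\lambda_2)\}.
$$
\end{theoremalph}

So each class on $\T^3$ has exactly one spectrum with a repeated exponent. For $d\geq4$ we do not determine all the boundary points that are realized.

\subsection*{Methods of proof}

As in \cite{BKRH}, which builds on Baraviera and Bonatti \cite{BB}, we deform $L$ on the base of a high Rokhlin tower, and we obtain exact values from a topological argument. The deformation is made of oscillating shears, in the manner of convex integration \cite{MS}. It gives the derivative over the tower the desired singular values outside a set of small measure. Without domination this gives no useful lower bound on the exponents, since one visit to the exceptional set can cancel the growth of a long orbit segment.

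To prevent cancellation, we insert independent random rotations in cells of a very small size $\delta$, and then fix one realization. Orbits eventually revisit cells, so independence controls only a finite time. We pass to infinite time by showing that the iterates of any vector field along an unstable leaf consist mostly of pieces with bounded $C^r$ geometry. This step combines Yomdin's use of Taylor polynomials \cite{Yomdin} with a growth lemma of the kind used for billiards \cite{CM}. Yomdin's method was applied to projective dynamics on surfaces in \cite{BCS,Burguet}. When $r$ is large, the family of pieces is so small compared with the number of cells that one realization works for all of them. The same estimate gives continuity of the exponents, by an argument modeled on Furstenberg and Kifer \cite{FK}.

For Theorem \ref{thm-rigid}, we apply Ledrappier's invariance principle \cite{Ledrappier} with nonuniform holonomies, following Viana \cite{Viana}. It produces an invariant conformal structure or an invariant foliation. Both are known sources of rigidity: see \cite{KS03} for the first, and \cite{GanShi,GogolevShi} for the second in the presence of a dominated splitting. We give direct arguments, which need no domination inside the stable bundle.

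\subsection*{Outline of the paper}

Section \ref{sec-prelim} states the known results that we use. Section \ref{sec-flex} proves Theorem \ref{thm-rel}, a form of Theorem \ref{thm-flex} relative to an invariant subspace. Section \ref{sec-rigid} proves Theorem \ref{thm-rigid}. Section \ref{sec-three} combines these results to prove Theorem \ref{thm-three}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Lyapunov exponents and Anosov diffeomorphisms}

If a linear cocycle over an ergodic system has spectrum $\lambda=(\lambda_1,\ldots,\lambda_\ell)$ and $1\leq k<\ell$, then the two largest exponents of its $k$-th exterior power are
\begin{equation}\label{eq-wedge}
S_k(\lambda)\qquad\text{and}\qquad S_k(\lambda)-(\lambda_k-\lambda_{k+1}).
\end{equation}

We write $\R^d=E^u\oplus E^s$ for the hyperbolic splitting of $L$, and $E^u_f$, $E^s_f$ for the bundles of an Anosov diffeomorphism $f$. If $L$ is the linear part of $f$ and $f$ is lifted to $\R^d$, there is a homeomorphism $h$ of $\R^d$ commuting with integer translations such that $h\circ f=L\circ h$ \cite{Manning}. We use freely the cone criterion, the stable manifold theorem and Markov partitions; see \cite{KH}. If $f$ is conservative and $C^2$, its invariant foliations are absolutely continuous. Consequently, in every unstable leaf, the forward orbit of Lebesgue almost every point equidistributes to $m$.

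\subsection{Polynomials and smooth maps}

\begin{lemma}[\cite{BG}]\label{lem-remez}
If $P\neq0$ is a real polynomial of degree at most $r$ and $B\subset\R^u$ is a ball, then for all $t>0$,
$$
\vol\{x\in B:|P(x)|\leq t\sup\nolimits_B|P|\}\leq4u\,t^{1/r}\vol B.
$$
\end{lemma}

\begin{lemma}[\cite{KT}]\label{lem-net}
A $C^r$-bounded set of maps from the unit ball of $\R^u$ to a Euclidean space has, for each $\eta\in(0,1)$, an $\eta$-net in the uniform norm with at most $\exp(C\eta^{-u/r})$ elements. Here $C$ depends only on $r$, the dimensions and the $C^r$ bound.
\end{lemma}

\subsection{Cocycles with one exponent}

\begin{lemma}[{\cite[Theorem 1]{Ledrappier}}]\label{lem-ledrappier}
Let $T$ be an invertible measure-preserving map of a Lebesgue probability space $(X,\mu)$. Let $\mathcal B$ be a sub-$\sigma$-algebra such that $T^{-1}\mathcal B\subset\mathcal B$ and the $T^n\mathcal B$ generate. Let $A:X\to GL(s,\R)$ be $\mathcal B$-measurable, with $\log\|A^{\pm1}\|$ integrable and all Lyapunov exponents equal. Then the conditional measures $\mu_x$ of any invariant probability on $X\times\mathbb P(\R^s)$ projecting to $\mu$ depend $\mathcal B$-measurably on $x$, modulo null sets.
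\end{lemma}

\begin{lemma}[{Furstenberg; see \cite[Section 3.2]{Zimmer}}]\label{lem-furstenberg}
The stabilizer in $GL(s,\R)$ of a probability measure on $\mathbb P(\R^s)$ preserves either an inner product up to scale, or a nonempty finite set of proper nonzero subspaces.
\end{lemma}

\begin{lemma}[\cite{KS17}]\label{lem-linear}
Let $f$ be a conservative $C^2$ Anosov diffeomorphism whose negative exponents coincide. On an invariant union of stable leaves of full measure, there is a measurable family of $C^1$ diffeomorphisms $\Phi_x:W^s(x)\to E^s_f(x)$ such that
$$
\Phi_x(x)=0,\qquad D\Phi_x(x)=I,\qquad \Phi_{fx}\circ f=Df(x)\circ\Phi_x,
$$
and $\Phi_y\circ\Phi_x^{-1}$ is affine whenever $y\in W^s(x)$.
\end{lemma}

\section{Anosov diffeomorphisms with prescribed simple spectrum}\label{sec-flex}

We prove a stronger statement than Theorem \ref{thm-flex}, in which only the exponents along an invariant subspace are changed. The extra generality is needed for Theorem \ref{thm-three}.

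\subsection{Statement in the relative form}

Let $\R^d=E\oplus E'$ be an $L$-invariant splitting. Put $\ell=\dim E$ and $u_E=\dim(E\cap E^u)$, and assume $\ell\geq2$. A diffeomorphism $H$ of $\T^d$ \emph{acts along $E$} if it has a lift $x\mapsto x+\varphi(x)$, where $\varphi$ is periodic with values in $E$. The derivative of $g=L\circ H$ then preserves $E$ and induces $L$ on $\R^d/E$. So the spectrum of $g$ consists of the spectra of $Dg|_E$ and $L|_{E'}$.

\begin{theoremalph}\label{thm-rel}
Let $\xi_1>\cdots>\xi_\ell$ be nonzero numbers, exactly $u_E$ of them positive, with $S_\ell(\xi)=S_\ell(\lambda(L|_E))$. If $0<u_E<\ell$, assume also that $S_{u_E}(\xi)<S_{u_E}(\lambda(L|_E))$. Then there is a conservative $C^\infty$ diffeomorphism $H$ acting along $E$ such that
\begin{enumerate}
\item $g=L\circ H$ is Anosov and the spectrum of $Dg|_E$ is $\xi$;
\item $g$ is joined to $L$ by a path of conservative $C^\infty$ Anosov diffeomorphisms.
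\end{enumerate}
\end{theoremalph}

Fix $\varepsilon\in(0,1)$ so small that every $p$ in the cube
$$
\cP=\{p\in\R^\ell:\ S_\ell(p)=S_\ell(\xi),\ |S_k(p)-S_k(\xi)|\leq\varepsilon\text{ for }1\leq k<\ell\}
$$
satisfies the hypotheses on $\xi$ and has $p_k-p_{k+1}\geq10\varepsilon$ for all $k$. Fix $c>0$ such that all exponents of $L$ and all entries of all $p\in\cP$ have modulus greater than $5c$. Choose an inner product for which the intersections of $E,E'$ with $E^u,E^s$ are mutually orthogonal, and
$$
\|L^{-1}|_{E^u}\|\leq e^{-c},\qquad\|L|_{E^s}\|\leq e^{-c}.
$$
Write $v=v^u+v^s$, and put $\cC^u_a=\{|v^s|\leq a|v^u|\}$ and $\cC^s_a=\{|v^u|\leq a|v^s|\}$.

\begin{definition}
An invertible matrix $B$ is \emph{$n$-hyperbolic} if every $v\in\cC^u_3$ satisfies $Bv\in\cC^u_{1/3}$ and $|(Bv)^u|\geq2e^{cn}|v^u|$, and the same holds for $B^{-1}$ with $u$ and $s$ exchanged.
\end{definition}

The remaining constants will be chosen in the order $\theta$, $\kappa$, $n$, $r$, $t$, $\delta$.

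\subsection{Auxiliary lemmas}

\subsubsection{Prescribing the derivative over a tower}

Cubes are open and are taken in orthonormal coordinates. Let $N_{ij}$ be the matrix whose only nonzero entry is a $1$ in position $(i,j)$.

\begin{lemma}\label{lem-shear}
For each $\theta\in(0,1)$ there is $\Theta\geq1$ with the following property. Let $Q$ be a cube, $i\neq j$, and $z_0,\eta>0$. There are a finite disjoint union of cubes $Q'\subset Q$ with $\vol Q'\geq(1-\theta)\vol Q$, and a smooth family of conservative diffeomorphisms $H_z$, $|z|\leq z_0$, with $H_0=\mathrm{id}$, such that
\begin{enumerate}
\item $H_z$ is supported in a fixed compact subset of $Q$ and changes only the coordinates $i$ and $j$;
\item $DH_z$ is everywhere within $\eta$ of the segment $\{I+tzN_{ij}:-\Theta\leq t\leq1\}$;
\item $DH_z$ is within $\eta$ of $I+zN_{ij}$ on $Q'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth $1$-periodic function $\phi$ with $\phi''\leq1$, and with $\phi''=1$ on an interval of length $1-\theta/4$. Put $\Theta=\max|\phi''|$. Let $\chi:Q\to[0,1]$ be smooth, compactly supported, and equal to $1$ on a subcube of relative volume $1-\theta/4$. For large $\tau$, put $\Psi(x)=z\tau^{-2}\chi(x)\phi(\tau x_j)$. Let $H_z$ be the time-one map of the divergence-free field
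$$
\dot x_i=\partial_j\Psi,\qquad\dot x_j=-\partial_i\Psi.
$$
The derivative of this field is $z\chi\phi''(\tau x_j)N_{ij}+O(\tau^{-1})$. Since $\dot x_i=O(\tau^{-1})$ and $\dot x_j=O(\tau^{-2})$, both $\chi$ and $\tau x_j$ vary by $O(\tau^{-1})$ in unit time. As $N_{ij}^2=0$, the variational equation gives
$$
DH_z(x)=I+z\chi(x)\phi''(\tau x_j)N_{ij}+O(\tau^{-1}),
$$
uniformly for $|z|\leq z_0$. Take $\tau$ large and choose $Q'$ inside $\{\chi=1,\ \phi''(\tau x_j)=1\}$.
\end{proof}

\begin{proposition}\label{prop-tower}
There is $K\geq1$ such that, for each $\theta\in(0,1)$ and all sufficiently large $n$, the following objects exist: an orthonormal basis $e_1,\ldots,e_d$ whose first $\ell$ vectors span $E$; finite disjoint unions of cubes $U'\subset U\subset\T^d$; and a smooth family $H_p$, $p\in\cP$, of conservative diffeomorphisms acting along $E$ and compactly supported in $U$. They satisfy:
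\begin{enumerate}
\item the sets $U,LU,\ldots,L^{n-1}U$ are disjoint, and $n\,m(U')\geq1-\theta$;
\item for $x\in U$, the matrix $B=L^nDH_p(x)$ is $n$-hyperbolic and $\|B^{\pm1}\|\leq e^{Kn}$;
\item for $x\in U'$, we have $B|_E=O\diag(e^{np_1},\ldots,e^{np_\ell})(I+Z)$, where $O$ is orthogonal and $\|Z\|\leq1/n$.
\end{enumerate}
Moreover, $H_p$ is joined to the identity by a path of conservative diffeomorphisms supported in $U$ and satisfying (2).
\end{proposition}

\begin{proof}
By polar decomposition, $L^n=O\Delta$, where $O$ is orthogonal and preserves $E,E',E^u,E^s$, and $\Delta$ is positive and diagonal in an orthonormal basis adapted to these subspaces. Order the basis so that $\Delta|_E=\diag(e^{nq_1},\ldots,e^{nq_\ell})$ with $q_1\geq\cdots\geq q_\ell$. Then $S_\ell(q)=S_\ell(p)$, and $q\to\lambda(L|_E)$ as $n\to\infty$.

We pass from $q$ to $p$ in $J$ rounds. In each round, for $k=1,\ldots,\ell-1$ in turn, add $(S_k(p)-S_k(q))/J$ to the $k$-th entry and subtract it from the next one. All the intermediate vectors lie within $O(1/J)$ of the segment $[q,p]$. We can therefore fix $J$, independently of $\theta$ and $n$, so that for large $n$ all entries keep their signs, have modulus at least $4c$, and change by at most $c$ at each move. When $k=u_E$, the $k$-th entry decreases. This is where the entropy inequality is used.

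Each move replaces a block $\diag(a,b)$ of the diagonal matrix by a block $\diag(a',b')$ with $a'b'=ab$. Put $\gamma=\sqrt{ab}$ and $\gamma'=\gamma(a'/a-1)$. We perform the move in four steps:
\begin{equation}\label{eq-chain}
\begin{pmatrix}a&0\\0&b\end{pmatrix}\to
\begin{pmatrix}a&\gamma\\0&b\end{pmatrix}\to
\begin{pmatrix}a'&\gamma\\\gamma'&b\end{pmatrix}\to
\begin{pmatrix}a'&0\\\gamma'&b'\end{pmatrix}\to
\begin{pmatrix}a'&0\\0&b'\end{pmatrix}.
\end{equation}
Each step adds a multiple of one column to the other. So it is right multiplication by some $I+zN_{ij}$, with $z$ smooth in $p$. There are $J'=4J(\ell-1)$ steps in all. Let $\Theta$ be given by Lemma \ref{lem-shear} for $\theta/(2J')$.

Consider $X=(1-t)X_0+tX_1$, where $X_0\to X_1$ is a step of \eqref{eq-chain} and $-\Theta\leq t\leq1$. Then $\det X=ab$ and $\|X\|\leq6\Theta e^{cn}\max(a,b)$. If both coordinates are unstable, it follows that $\|X^{-1}\|\leq6\Theta e^{-3cn}$. If both are stable, then $\|X\|\leq6\Theta e^{-3cn}$. In the remaining case $k=u_E$, we have $a'\leq a$, and hence
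$$
X_{11}\geq a',\qquad |X_{12}|,|X_{21}|\leq2\Theta\gamma\leq2\Theta e^{-4cn}a'.
$$
In the factorization
$$
X=\begin{pmatrix}1&0\\X_{21}/X_{11}&1\end{pmatrix}
\begin{pmatrix}X_{11}&0\\0&ab/X_{11}\end{pmatrix}
\begin{pmatrix}1&X_{12}/X_{11}\\0&1\end{pmatrix},
$$
the outer factors thus tend to $I$ as $n\to\infty$, while $X_{11}\geq e^{4cn}$ and $ab/X_{11}\leq b'\leq e^{-4cn}$. Let $\widetilde X$ be the full matrix formed by $X$ and the other diagonal entries. In all three cases, $O\widetilde X(I+Z)$ is $n$-hyperbolic whenever $n$ is large and $\|Z\|\leq1/n$. Since $\Theta$ does not depend on $n$, this matrix and its inverse have norm at most $e^{Kn}$ for large $n$, with $K$ independent of $\theta$.

By Rokhlin's lemma and inner regularity, there is a compact set of measure greater than $(1-\theta/2)/n$ whose images under $L^j$, $0\leq j<n$, are disjoint. A small neighborhood of it has the same property. Choose in this neighborhood a finite disjoint union of cubes $U=U_0$ with $n\,m(U)\geq1-\theta/2$. For $i=1,\ldots,J'$, apply Lemma \ref{lem-shear} to the $i$-th step in every cube of $U_{i-1}$. This gives diffeomorphisms $H_p^i$ and a union of cubes $U_i\subset U_{i-1}$ that does not depend on $p$. Put
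$$
H_p=H_p^1\circ\cdots\circ H_p^{J'},\qquad U'=U_{J'}.
$$
Then (1) holds. At a point of $U_{i-1}\setminus U_i$, the maps $H_p^j$ with $j>i$ are locally the identity, and each $DH_p^j$ with $j<i$ is evaluated at a point of $U_j$. So if the errors $\eta$ are small enough, $L^nDH_p$ has the form $O\widetilde X(I+Z)$ considered above. On $U'$ all the steps are completed. This proves (2) and (3). Finally, shrinking the coefficients $z$ to zero one at a time, starting with the last, gives the required path.
\end{proof}

Enlarge $K$ so that it also bounds $\log\|L^{\pm1}\|$ and the moduli of the entries of all $p\in\cP$. From now on,
$$
C_0=d(K+1),\qquad\theta=\frac{\varepsilon}{40C_0}.
$$

\subsubsection{Rotations in small cells}

For $1\leq k<\ell$, put $e_{[k]}=e_1\wedge\cdots\wedge e_k$. We extend $R\in SO(E)$ by the identity on $E'$, and we also write $R$ for its action on $\Lambda^kE$. The next lemma is stated in orthonormal coordinates, so $\kappa$ does not depend on $n$.

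\begin{lemma}\label{lem-rotation}
There are a closed ball $\mathcal R$ about $I$ in $SO(E)$, an open set $W_0$ compactly contained in the unit cube with $\vol W_0\geq1-\theta$, a number $\kappa\in(0,1)$, and a smooth family $G_R$, $R\in\mathcal R$, of conservative diffeomorphisms acting along $E$ and supported in a fixed compact subset of the unit cube, such that
\begin{enumerate}
\item $G_I=\mathrm{id}$, $\|DG_R^{\pm1}-I\|\leq1/100$ everywhere, and $DG_R=R$ on $W_0$;
\item for $1\leq k<\ell$ and every unit vector $w\in\Lambda^kE$, the normalized Haar measure of $\{R\in\mathcal R:|\langle Rw,e_{[k]}\rangle|\leq2\kappa\}$ is at most $8^{-1/\theta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take for $W_0$ a finite union of balls with disjoint closures. Near one of them, centered at the origin, put $G_R(x)=\exp(\chi(|x|)\log R)x$. Here $\chi=1$ on the ball and $\chi=0$ outside a slightly larger ball. This map rotates each sphere, so it is conservative, and (1) holds if $\mathcal R$ is small.

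The $SO(E)$-orbit of $e_{[k]}$ spans $\Lambda^kE$. So the analytic function $R\mapsto\langle Rw,e_{[k]}\rangle$ is not identically zero, and its zero set is null. Compactness of the unit sphere gives a uniform $\kappa$.
\end{proof}

Fix $n$ so large that Proposition \ref{prop-tower} holds and
\begin{equation}\label{eq-n}
cn\geq4u\log36,\qquad\log(2/\kappa)\leq C_0\theta n,\qquad(1+1/n)^d\leq1+\kappa/2.
\end{equation}
For small $\delta>0$, choose disjoint cubes of side $\delta$ in $U'$ that fill a proportion at least $1-\theta$ of $U'$. We call them \emph{cells}. Let $W$ be the union of the rescaled copies of $W_0$ in the cells. Then
\begin{equation}\label{eq-W}
n\,m(W)\geq1-3\theta.
\end{equation}
A \emph{configuration} $\omega=(R_Q)$ assigns an element of $\mathcal R$ to each cell $Q$. Let $G_\omega$ be the rescaled copy of $G_{R_Q}$ on each cell $Q$, and the identity elsewhere. Define
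$$
g=g_{p,\omega}=L\circ H_p\circ G_\omega.
$$
If $x\in U$, then $g^jx\notin U$ for $0<j<n$, and
\begin{equation}\label{eq-block}
Dg^n(x)=L^nDH_p(G_\omega x)\,DG_\omega(x).
\end{equation}
We call these $n$ steps a \emph{block}. Every orbit splits into blocks and \emph{free steps}, at which the derivative is $L$.

For $1\leq k<\ell$, put $A^N(x)=\Lambda^k(Dg^N(x)|_E)$ and $A=A^1$. Let $\hat g$ be the induced map of $\T^d\times\mathbb P(\Lambda^kE)$. Below, $C$ denotes constants that may depend on the choices made so far and on the order of differentiation. They never depend on $\delta$, $\omega$, $p$ or the number of iterates.

\begin{lemma}\label{lem-geometry}
The map $g$ is a conservative Anosov diffeomorphism. When lengths are measured in units of $\delta$, the following hold.
\begin{enumerate}
\item Each lifted unstable leaf is the graph of a map $E^u\to E^s$ whose derivatives of each positive order are bounded by $C$.
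\item In the coordinates on the leaves given by projection to $E^u$, we have $\|D^jg^{-N}\|\leq Ce^{-cN}$ for $j\geq1$, and $\log\Jac g^{-N}$ is $C$-Lipschitz.
\item There is a constant $\beta$, independent of $j$, such that $\widehat A=A^N\circ g^{-N}$ satisfies $\sup\|D^j\widehat A\|\cdot\sup\|\widehat A^{-1}\|\leq Ce^{\beta N}$ along the leaves, for $j\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix \eqref{eq-block} maps $\cC^u_1$ into $\cC^u_{1/2}$ and expands the unstable component there by at least $e^{cn}$. Its inverse has the corresponding property for $\cC^s_1$. A free step also preserves the cones strictly, with expansion at least $e^c$. Incomplete blocks contribute bounded factors. By the cone criterion, $g$ is Anosov, with rate $c$ and uniform constants. At the start of a block or a free step we have $E^u_g\subset\cC^u_1$. At any other point, $L^jE^u_g\subset\cC^u_1$ for some $0<j<n$. So the unstable leaves have bounded slope. Being complete, they are entire graphs.

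In units of $\delta$, the derivatives of $g^{\pm1}$ of each positive order are uniformly bounded. The stable manifold theorem gives (1), and (2) for $j=1$. For $j\geq2$, the chain rule and induction on $j$ bound $\|D^jg^{-N}\|$ by $C\sum_{i<N}e^{-c(N-i)}e^{-2ci}\leq Ce^{-cN}$. The bound for the Jacobian is obtained by summing a geometric series. Finally, $\widehat A$ is a product of $N$ matrix functions with uniformly bounded derivatives, so $\|D^j\widehat A\|\leq CN^j(1+\sup\|A\|)^N$. This gives (3).
\end{proof}

Balls and Lebesgue measure in an unstable leaf will always refer to the coordinates in (2).

\subsubsection{Regularity of vector fields along unstable leaves}

In this part, lengths are measured in units of $\delta$. A \emph{$C^r$ field} is a nowhere vanishing $C^r$ map $v:D\to\Lambda^kE$ on an open subset $D$ of an unstable leaf. If $D$ is a ball, let $\nu_v$ be the image of normalized Lebesgue measure under $x\mapsto(x,[v(x)])$. We call $v$ \emph{initial} if $D$ is a ball and $v$ extends to a $C^r$ field near $\overline D$. We call $v$ a \emph{$t$-piece of order $r$} if $D$ is a ball of radius $t\leq1$ and
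\begin{equation}\label{eq-piece}
t^j\sup_D\|D^jv\|\leq\inf_D|v|,\qquad1\leq j\leq r.
\end{equation}
For a piece, $\sup|v|\leq3\inf|v|$.

\begin{lemma}\label{lem-growth}
Let $r\geq2\beta/c$ be a positive integer and $\eta>0$. There is $t\in(0,1)$, independent of $\delta,\omega,p,k$, with the following property. For every initial $C^r$ field $v$, all sufficiently large $j$, and every Borel function $F:\T^d\times\mathbb P(\Lambda^kE)\to[0,1]$,
$$
\int F\,d\hat g^j_*\nu_v\leq\eta+2\sup\left\{\int F\,d\nu_w:\ w\text{ is a $t$-piece of order }r\right\}.
$$
\end{lemma}

\begin{proof}
For a field $v$ on $D$, let $\rho_v(x)$ be the largest $t\leq1$ such that $B(x,t)\subset D$ and $v|_{B(x,t)}$ is a $t$-piece. Condition \eqref{eq-piece} passes to smaller balls, so $\rho_v$ is $1$-Lipschitz. Put $\alpha=1/(2r)$.

We first consider the change of variables. If $t=\rho_v(x)$, the chain rule and Lemma \ref{lem-geometry}(2) give, on $g^NB(x,t)$,
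$$
\|D^j(v\circ g^{-N})\|\leq C\sum_{i=1}^j(te^{cN})^{-i}\inf_{B(x,t)}|v|,\qquad 1\leq j\leq r.
$$
Also, $g^NB(x,t)$ contains the ball of radius $C^{-1}te^{cN}$ about $g^Nx$. Hence
\begin{equation}\label{eq-gain}
\rho_{v\circ g^{-N}}(g^Nx)\geq C^{-1}\min\{1,e^{cN}\rho_v(x)\}.
\end{equation}

Next we consider multiplication by $\widehat A=A^N\circ g^{-N}$. Let $v$ be a field and $w=\widehat Av$. On $B(x,\rho_v(x))$, Lemma \ref{lem-geometry}(3) gives
$$
\|D^rw\|\leq Ce^{\beta N}\rho_v(x)^{-r}\inf|w|.
$$
Put $\sigma=\sigma(x)=c_1e^{-\beta N/r}\rho_v(x)$, where the constant $c_1\leq1/2$ is so small that $(2\sigma)^r\|D^rw\|\leq\frac12\inf|w|$ on $B(x,2\sigma)$. Let $P$ be the Taylor polynomial of $w$ at $x$ of degree $r-1$, and let $\|P\|$ be its supremum on this ball. On the same ball,
$$
\tfrac12|w|\leq|P|\leq\tfrac32|w|,\qquad\sigma^j\|D^jw\|\leq C\|P\|\quad(1\leq j\leq r).
$$
Let $y\in B(x,\sigma)$ and $a=|P(y)|/\|P\|\leq1$. If the constant $c_2$ is small, then on $B(y,c_2a\sigma)$ we have
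$$
(c_2a\sigma)^j\|D^jw\|\leq a\|P\|/3\leq|w|\qquad(1\leq j\leq r).
$$
Therefore $\rho_w(y)\geq c_2\sigma|P(y)|/\|P\|$. Apply Lemma \ref{lem-remez} to the coordinate of $P$ with the largest supremum. Since $\alpha<1/r$, we obtain
\begin{equation}\label{eq-local}
\frac1{\vol B(x,\sigma)}\int_{B(x,\sigma)}\rho_w^{-\alpha}\leq C\sigma(x)^{-\alpha}.
\end{equation}
Let $\mu$ be a measure on $D$ whose density has a $C$-Lipschitz logarithm. The function $\sigma$ is $\frac12$-Lipschitz. So each $x\in B(y,\sigma(y)/2)$ satisfies $y\in B(x,\sigma(x))$ and $\sigma(x)\leq2\sigma(y)$. Integrating \eqref{eq-local} and using Fubini's theorem, we get
\begin{equation}\label{eq-loss}
\int\rho_w^{-\alpha}\,d\mu\leq Ce^{\alpha\beta N/r}\int\rho_v^{-\alpha}\,d\mu.
\end{equation}

Now let $v$ be initial. Put $v_j=(A^jv)\circ g^{-j}$, let $\mu_j$ be the image under $g^j$ of normalized Lebesgue measure on $D$, and set $Z_j=\int\rho_{v_j}^{-\alpha}\,d\mu_j$. By Lemma \ref{lem-geometry}(2), inequality \eqref{eq-loss} applies to every $\mu_j$. Together with \eqref{eq-gain}, it gives
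$$
Z_{j+N}\leq Ce^{\alpha\beta N/r}\left(e^{-\alpha cN}Z_j+1\right)\qquad(j\geq0,\ N\geq1).
$$
We have $Z_0<\infty$, because $\rho_v$ is bounded below by a multiple of the distance to $\partial D$. So all $Z_j$ are finite. Since $\beta/r\leq c/2$, we can fix $N$ such that $Z_{j+N}\leq Z_j/2+C$. Thus $Z_j\leq C$ for all large $j$, with $C$ independent of $v$.

For such $j$, we have $\mu_j\{\rho_{v_j}<2t\}\leq Ct^\alpha$. If $\rho_{v_j}(y)\geq2t$, then $v_j|_{B(x,t)}$ is a $t$-piece for all $x\in B(y,t)$. Averaging over these balls shows that $\int F\,d\hat g^j_*\nu_v$ is at most $Ct^\alpha+e^{Ct}\sup_w\int F\,d\nu_w$. Take $t$ small.
\end{proof}

\subsubsection{Choice of the rotations}

We return to the original unit of length, so that a $t$-piece has radius $t\delta$. Put
$$
T_0=\lceil2c^{-1}\log(1/\delta)\rceil,\qquad T=\lceil T_0/\theta\rceil.
$$
Say that two points of $\T^d$ are \emph{near} if their distance is at most $2\sqrt d\,\delta$, which is twice the diameter of a cell.

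\begin{lemma}\label{lem-collision}
Fix $t\in(0,1)$ and let $\delta$ be small enough. Let $\mu$ be normalized Lebesgue measure on a ball $D$ of radius $t\delta$ in an unstable leaf. For $j\geq T_0$, $0\leq i<j$ and $z\in\T^d$,
$$
\mu\{x:g^jx\text{ is near }z\}\leq C\delta^{1/2},\qquad
\mu\{x:g^jx\text{ is near }g^ix\}\leq C\delta^{1/2}.
$$
\end{lemma}

\begin{proof}
Tile the leaf containing $g^jD$ by unit cubes $Y$. We claim that $\Jac g^{-j}$ varies on each $Y$ by a factor at most $C\delta^{-1/2}$. Since $g^{-T_0}Y$ has diameter at most $C\delta^2$, Lemma \ref{lem-geometry}(2) reduces the claim to $j=T_0$.

Write matrices in block form with respect to $E^u\oplus E^s$. If $B$ is $n$-hyperbolic, then $(Bv)^u\neq0$ for nonzero $v\in\cC^u_3$. Hence $B_{uu}$ is invertible and $\|B_{uu}^{-1}B_{us}\|\leq1/3$. On any $u$-dimensional subspace in $\cC^u_2$, the Jacobian of $B$ in the $E^u$ coordinates is therefore within a factor $3^u$ of $|\det B_{uu}|$. Put $\psi=\log|\det(DH_p)_{uu}|$. This function is smooth, vanishes outside $U$, and does not depend on $\delta$ or $\omega$. The unstable Jacobian of $g$ at $x$ equals $|\det L|_{E^u}|$ if $x\notin U$. By \eqref{eq-block}, it is within a factor $6^u$ of
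$$
|\det L|_{E^u}|\,e^{\psi(G_\omega x)}=|\det L|_{E^u}|\,e^{\psi(x)+O(\delta)}
$$
if $x\in U$. The backward orbits of two points of $Y$ converge exponentially, so the sums of $\psi$ along them differ by at most $C$. Each visits $U$ at most $T_0/n+1$ times in $T_0$ steps. The Jacobian thus varies by a factor at most $C\,36^{uT_0/n}$, and the claim follows from \eqref{eq-n}.

For small $\delta$, every set $g^{-j}Y$ that meets $D$ lies in the concentric ball of twice the radius. By the claim, it now suffices to show that each of the two conditions confines $y=g^jx$ to a subset of $Y$ of volume at most $C\delta$. The graph over $Y$ has bounded diameter, so this is clear for the first condition.

For the second, put $l=j-i$ and work in the universal cover. There is a constant $l_0$ such that $g^{-l}$ is a $\frac12$-contraction in leaf coordinates for $l\geq l_0$. In that case $y\mapsto y-g^{-l}y$ has image of bounded diameter on $Y$, and its $E^u$ component shrinks distances by a factor at most $2$. So it lies within $C\delta$ of $\Z^d$ only on a bounded number of balls of radius $C\delta$. If $l<l_0$, then $g^{-l}$ is $C\delta$-close to $(L\circ H_p)^{-l}$ in the uniform distance. The maps $L\circ H_p$ form a compact family of Anosov diffeomorphisms, by Lemma \ref{lem-geometry} with all $R_Q=I$. Their periodic points are nondegenerate, so $y$ lies within $C\delta$ of one of the boundedly many fixed points of $(L\circ H_p)^l$.
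\end{proof}

We now fix $r$ and $t$. If distances in $p$ and $x$ are divided by $\delta$, the map $(p,x,[w])\mapsto(p,\hat g_{p,\omega}(x,[w]))$ is $C$-Lipschitz. Since $T\leq C\log(1/\delta)$, there is a constant $\beta'$ such that
\begin{equation}\label{eq-lip}
(p,x,[w])\mapsto\hat g_{p,\omega}^j(x,[w])\quad\text{is $\delta^{-\beta'}$-Lipschitz for }0\leq j\leq T,
\end{equation}
for all small $\delta$. Fix an integer $r\geq\max\{2\beta/c,\,10u(\beta'+2)\}$. Let $t$ be given by Lemma \ref{lem-growth} for $\eta=\theta$.

The vectors that may fail to grow over a block starting in $W$ form the set
$$
\Omega=\bigcup_Q\left\{(x,[w]):\ x\in W\cap Q,\ |\langle R_Qw,e_{[k]}\rangle|\leq\kappa|w|\right\}.
$$

\begin{proposition}\label{prop-random}
For all small $\delta$ there is a configuration $\omega$ with the following property. For every $p\in\cP$, every $1\leq k<\ell$ and every $t$-piece $v$ of order $r$ for $g_{p,\omega}$,
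\begin{equation}\label{eq-hits}
\nu_v\left\{z:\ \#\{T_0\leq j<T:\hat g^jz\in\Omega\}\geq\theta T/n\right\}\leq\theta.
\end{equation}
\end{proposition}

\begin{proof}
Normalize each $t$-piece so that $|v|=1$ at its center, and lift the center to a fixed fundamental domain. Rescaling its domain, we describe the piece by a map $\Gamma$ from the unit ball $\mathbb B\subset E^u$ to $\R^d\times\Lambda^kE$. By Lemma \ref{lem-geometry}(1) and \eqref{eq-piece}, these maps form a $C^r$-bounded set as $p$ and $\omega$ vary, and their second components have norm at least $1/3$. By Lemma \ref{lem-net}, the set of all triples $(k,p,\Gamma)$ has a $\delta^{\beta'+2}$-net $\mathcal N$, independent of $\omega$, with
$$
\log\#\mathcal N\leq C\delta^{-1/10}.
$$

Choose the $R_Q$ independently, with normalized Haar measure on $\mathcal R$. Put $M=\lceil\delta^{-1/5}\rceil$. Define $\Omega^+$ like $\Omega$, with $W\cap Q$ replaced by $Q$ and $\kappa$ by $2\kappa$. Fix $(k,p,\Gamma)\in\mathcal N$ and $y=(y_1,\ldots,y_M)\in\mathbb B^M$. Follow the $M$ orbit segments
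$$
\hat g_{p,\omega}^j\Gamma(y_i),\qquad0\leq j<T,
$$
one after another. Call a visit to a cell \emph{fresh} if the cell has not been visited earlier in this order. Let $\mathcal E$ be the event that at least $\theta MT/n$ fresh visits lie in $\Omega^+$.

Reveal each $R_Q$ at the first visit to $Q$. At a fresh visit, the point and the direction are determined by the rotations already revealed. By Lemma \ref{lem-rotation}(2), the conditional probability that this visit lies in $\Omega^+$ is at most $8^{-1/\theta}$. For $T\geq n$ there are at most $2MT/n$ fresh visits. Summing over the subsets of their indices gives
$$
\operatorname{Prob}(\mathcal E)\leq2^{2MT/n}\,8^{-MT/n}=2^{-MT/n}.
$$
By Fubini's theorem and Markov's inequality, the probability that $\mathcal E$ holds for a set of $y$ of normalized measure at least $\theta^M/2$ is at most $2\theta^{-M}2^{-MT/n}$. This is less than $e^{-M}$ for small $\delta$, since $T\to\infty$. As $e^{-M}\#\mathcal N<1$, we can fix $\omega$ such that
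\begin{equation}\label{eq-good}
\vol\{y:\mathcal E\text{ holds}\}<\tfrac12\theta^M\vol\mathbb B^M\quad\text{for every element of }\mathcal N.
\end{equation}

Suppose that \eqref{eq-hits} fails for some $k$, $p$ and some piece $\Gamma$. Let $Y\subset\mathbb B$ correspond to the set in \eqref{eq-hits}; it has normalized measure greater than $\theta$. Choose $y$ uniformly in $Y^M$ and follow the orbit segments in the same order. By Lemma \ref{lem-collision}, with probability at least
$$
1-C\theta^{-2}M^2T^2\delta^{1/2}\geq\tfrac12,
$$
no point with time index $j\geq T_0$ is near an earlier point. Now replace $(k,p,\Gamma)$ by a closest element of $\mathcal N$. By \eqref{eq-lip}, all points and directions move by at most $C\delta^2$. The distance from $W$ to the boundaries of the cells is at least $\delta/C$. So for these $y$, each visit to $\Omega$ at a time $j\geq T_0$ becomes a fresh visit in $\Omega^+$, and $\mathcal E$ holds. This contradicts \eqref{eq-good}.
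\end{proof}

\subsection{Proof of Theorem \ref{thm-rel}}

\begin{proof}[Proof of Theorem \ref{thm-rel}]
Fix $\delta$ and $\omega$ as in Proposition \ref{prop-random}, with $\delta$ so small that $\theta T\geq n$. Write $g_p=g_{p,\omega}$, and let $\lambda(p)$ be the spectrum of $Dg_p|_E$. The family $g_p$ is smooth in $p$. Fix $1\leq k<\ell$.

(1) We first show that every initial $C^r$ field $v$ for $g_p$ satisfies
\begin{equation}\label{eq-lower}
\liminf_{N\to\infty}\frac1N\int\log\frac{|A^N(x)w|}{|w|}\,d\nu_v(x,[w])\geq S_k(p)-\varepsilon.
\end{equation}
The function $F=\frac n{2T}\sum_{j<T}\mathbf 1_\Omega\circ\hat g^j$ takes values in $[0,1]$. By \eqref{eq-hits}, its integral over any $t$-piece of order $r$ is at most
$$
\theta+\frac n{2T}\left(\frac{\theta T}n+\frac{T_0}n+1\right)\leq3\theta.
$$
Lemma \ref{lem-growth} gives $\int F\,d\hat g^j_*\nu_v\leq7\theta$ for all large $j$. Hence
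\begin{equation}\label{eq-freq}
\limsup_{N\to\infty}\frac nN\sum_{j<N}\hat g^j_*\nu_v(\Omega)\leq14\theta.
\end{equation}

Let $x\in W$. By \eqref{eq-block}, Proposition \ref{prop-tower}(3) and \eqref{eq-n},
\begin{equation}\label{eq-regular}
\|A^n(x)\|\leq2e^{nS_k(p)},\qquad
|A^n(x)w|\geq\frac\kappa2e^{nS_k(p)}|w|\quad\text{if }(x,[w])\notin\Omega.
\end{equation}
Any block changes $\log|w|$ by at most $C_0n$, any free step changes it by at most $C_0$, and $|S_k(p)|\leq C_0$. Suppose that the orbit of $x$ equidistributes. Since $W$ is open, \eqref{eq-W} shows that the blocks starting in $W$ occupy at least $(1-3\theta)N-o(N)$ of the first $N$ steps. Using \eqref{eq-n} again, we get
$$
\log\frac{|A^N(x)w|}{|w|}\geq N\big(S_k(p)-7C_0\theta\big)-2C_0n\sum_{j<N}\mathbf 1_\Omega(\hat g^j(x,[w]))-o(N).
$$
Integrate, using bounded convergence and \eqref{eq-freq}. Since $35C_0\theta\leq\varepsilon$, this proves \eqref{eq-lower}.

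The first inequality of \eqref{eq-regular} gives in the same way $S_k(\lambda(p))\leq S_k(p)+7C_0\theta$. Applying \eqref{eq-lower} on a typical unstable leaf, we conclude that
\begin{equation}\label{eq-approx}
|S_k(\lambda(p))-S_k(p)|\leq\varepsilon.
\end{equation}
This holds for all $1\leq k<\ell$, and $S_\ell(\lambda(p))=S_\ell(p)$ because $g_p$ is conservative. Thus consecutive entries of $\lambda(p)$ differ by at least $6\varepsilon$. By \eqref{eq-wedge}, every exponent of $A$ other than the largest is at most $S_k(p)-5\varepsilon$.

(2) Consider the set of slow directions
$$
\mathcal S_p=\left\{(x,[w]):\ \limsup_{N\to\infty}\tfrac1N\log|A^N(x)w|\leq S_k(p)-2\varepsilon\right\}.
$$
Then $\nu_v(\mathcal S_p)=0$ for every $C^r$ field $v$ on a ball. Otherwise, we could restrict $v$ to a small ball around a Lebesgue density point, and obtain an initial field with $\nu_v(\mathcal S_p)$ arbitrarily close to $1$. The growth rates are uniformly bounded, so Fatou's lemma would contradict \eqref{eq-lower}.

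(3) We next prove that $p\mapsto S_k(\lambda(p))$ is continuous. Let $p_i\to p$. By Oseledets' theorem and absolute continuity, there is a constant initial field $v_i$ for $g_{p_i}$ that grows at the rate $S_k(\lambda(p_i))$ at almost every point of its ball. Let $\nu_i$ be a limit point of the measures $\frac1N\sum_{j<N}(\hat g_{p_i}^j)_*\nu_{v_i}$. It is invariant and projects to $m$, and
$$
\int\log\frac{|A_{p_i}(x)w|}{|w|}\,d\nu_i=S_k(\lambda(p_i)).
$$
Pass to a subsequence along which $\nu_i\to\nu$. Then $\nu$ is $\hat g_p$-invariant and projects to $m$.

We claim that $\nu(\mathcal S_p)=0$. Let $\mathcal K\subset\mathcal S_p$ be compact and $\eta>0$. Let $t'$ be given by Lemma \ref{lem-growth} for $\eta$ and the order $r+1$. By the Arzel\`a--Ascoli theorem, any sequence of normalized $t'$-pieces of order $r+1$ for the maps $g_{p_i}$, with $i\to\infty$, has a subsequence converging to a $C^r$ field. The limit lies on an unstable leaf of $g_p$, by the uniform backward contraction. By (2), its measure vanishes on $\mathcal K$. It follows that there is an open set $\mathcal O\supset\mathcal K$ such that, for all large $i$, every $t'$-piece $w$ of order $r+1$ for $g_{p_i}$ has $\nu_w(\mathcal O)\leq\eta$. Lemma \ref{lem-growth} gives $\nu_i(\mathcal O)\leq3\eta$, and so $\nu(\mathcal K)\leq\nu(\mathcal O)\leq3\eta$. This proves the claim.

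By the last sentence of (1), $\nu$-almost every vector grows at the rate $S_k(\lambda(p))$. Birkhoff's theorem now gives
$$
S_k(\lambda(p))=\int\log\frac{|A_p(x)w|}{|w|}\,d\nu=\lim_{i\to\infty}S_k(\lambda(p_i)).
$$
This applies to every subsequence along which $\nu_i$ converges, so continuity follows.

(4) By \eqref{eq-approx} and (3), the map $p\mapsto\xi+p-\lambda(p)$ is continuous and sends the cube $\cP$ into itself. At a fixed point, given by Brouwer's theorem, we have $\lambda(p)=\xi$. Take $H=H_p\circ G_\omega$. To join $g_p$ to $L$, first move each $R_Q$ to $I$ inside $\mathcal R$, and then use the path from Proposition \ref{prop-tower}. The cone argument of Lemma \ref{lem-geometry} applies along the whole path.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-flex}]
Apply Theorem \ref{thm-rel} with $E=\R^d$.
\end{proof}

\section{Anosov diffeomorphisms with repeated exponents}\label{sec-rigid}

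\begin{proof}[Proof of Theorem \ref{thm-rigid}]
Let $\lambda$ be the repeated exponent and $s=d-1$. Then $\lambda<0$, $\dim E^s=s\geq2$ and $\dim E^u=1$. The characteristic polynomial of every power $L^N$, $N\geq1$, is irreducible over $\mathbb Q$. Indeed, a monic integer factor without the unstable root would have constant term $\pm1$ and all its roots inside the unit disc.

(1) We begin with the space of unstable leaves. Let $\sigma_1\geq\cdots\geq\sigma_s$ be the singular values of $Df^n|_{E^s_f}$. Since $f$ is conservative,
$$
\frac{\sigma_1/\sigma_s}{\|Df^n|_{E^u_f}\|}\leq C\sigma_1\cdot\sigma_1\cdots\sigma_{s-1}\longrightarrow0
$$
uniformly. This is the bunching condition under which the $C^1$ section theorem \cite{HPS} shows that the unstable foliation is $C^1$.

Lift $f$ to $\R^d$, and let $h$ be its conjugacy with $L$. Each lifted stable leaf meets each lifted unstable leaf exactly once. So the space $\Sigma$ of lifted unstable leaves is a $C^1$ manifold, and the projection $\pi:\R^d\to\Sigma$ is a $C^1$ submersion that restricts to a diffeomorphism on every stable leaf. The group $\mathcal G$ generated by $\Z^d$ and $f$ acts on $\Sigma$ by $C^1$ diffeomorphisms. The map $h$ conjugates this action topologically to the affine action on $\R^d/E^u\cong E^s$. There, $\Z^d$ acts freely by translations, with dense orbits.

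(2) Choose a $Df$-invariant probability on the bundle $\mathbb P(E^s_f)$ that projects to $m$, and let $\mu_x$ be its conditional measures. For $y\in W^s(x)$, identify $E^s_f(y)$ with $E^s_f(x)$ by $D\Phi_x(y)$, where $\Phi_x$ comes from Lemma \ref{lem-linear}. These identifications are compatible with composition and commute with $Df$. We claim that they preserve the measures $\mu_x$ on a set of full measure.

Consider the local stable leaves of a Markov partition. Choose measurably one point in each of them and an orthonormal frame of $E^s_f$ at that point. Transport the frame along the local leaf by the identifications. In these frames, $Df|_{E^s_f}$ is constant on local stable leaves. Let $X_j$ be the union of the local leaves on which the transport and its inverse have norm at most $j$. The cocycle induced over the first return map to $X_j$ is log-integrable, has equal exponents, and is constant on local stable leaves. So Lemma \ref{lem-ledrappier} applies, with the $\sigma$-algebra of unions of these leaves. Since $m(X_j)\to1$, the claim holds on local stable leaves. By iteration it holds on global stable leaves.

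Apply the same argument to $f^{-1}$, using local unstable leaves and the derivatives of the unstable holonomies. It shows that, on a set of full measure, $D\pi(x)_*\mu_x$ depends only on $\pi(x)$. We obtain a $\mathcal G$-invariant field of measures on the projectivized tangent spaces of $\Sigma$, defined almost everywhere. Use a typical stable leaf and its chart $\Phi_x$ to identify $\Sigma$ with $\R^s$. By the claim, the field is almost everywhere equal to one measure $\mu_*$. The derivative of each element of $\mathcal G$ preserves $\mu_*$ almost everywhere, and hence everywhere by continuity. We treat the two alternatives of Lemma \ref{lem-furstenberg} in turn.

(3) Suppose that the stabilizer of $\mu_*$ preserves an inner product up to scale. Then $\mathcal G$ acts by conformal $C^1$ diffeomorphisms of $\R^s$. These are similarities: this is classical for $s=2$, and is Liouville's theorem for $s\geq3$ \cite{Gehring}. A similarity without fixed points is an isometry, so $\Z^d$ acts by isometries. By commutativity, the distance by which an element of $\Z^d$ moves a point is constant along a dense orbit, and hence is constant. So $\Z^d$ acts by translations.

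A homeomorphism that conjugates two dense groups of translations is affine. Thus $L|_{E^s}$ is linearly conjugate to the linear part of the similarity induced by $f$. Let $a$ be its ratio. The Euclidean norm on $\Sigma$ pulls back to a continuous $\Z^d$-invariant norm on $E^s_f$, which $Df$ multiplies by $a$. Therefore $\lambda=\log a=\lambda_2(L)=\cdots=\lambda_d(L)$, and the conclusion holds with a sublist of one element.

(4) Suppose that the stabilizer preserves a finite set of proper nonzero subspaces. Since $\R^s$ is connected, each element of $\mathcal G$ permutes them in the same way at all points. So a subgroup of finite index preserves the foliation parallel to one of them, say $F$. We replace $f$ by a power and $\Z^d$ by a lattice $N\Z^d$, and keep the same notation. This multiplies $\lambda$ and the exponents of $L$ by a common factor. Now $\mathcal G$ acts on $\R^s/F$ by $C^1$ diffeomorphisms, and the projection $\Pi:\R^d\to\R^s/F$ is an equivariant $C^1$ submersion.

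Under $h$, the relation of lying in the same coset of $F$ becomes a closed equivalence relation on $E^s$. It is invariant under a dense group of translations, and hence under all translations. Its classes are therefore the cosets of a closed subgroup homeomorphic to $F$. This subgroup is an $L$-invariant subspace $F_L$, with $0\neq F_L\neq E^s$. Put $V=E^s/F_L$ and $q=\dim V$. Let $\zeta(x)\in V$ be the projection of $h(x)$. There is a homeomorphism $V\to\R^s/F$ that takes $\zeta(x)$ to $\Pi(x)$. Let $\eta$ be the pullback of Lebesgue measure under it. We will show that
\begin{equation}\label{eq-det}
q\lambda=\log|\det L|_V|.
\end{equation}

Let $\psi(x)$ be the logarithm of the Jacobian of $Df(x)$ on the quotient by $\ker D\Pi$, and put $\psi_n=\sum_{j<n}\psi\circ f^j$. The function $\psi$ is continuous and periodic, and $\int\psi\,dm=q\lambda$. Let $J(x)>0$ be the Jacobian of $D\Pi(x)$ on the same quotient. The map induced by $f^n$ on $\R^s/F$ has Jacobian $e^{\psi_n(y)}J(f^ny)/J(y)$ at $\Pi(y)$.

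Let $B$ be the unit ball of $V$, and choose a linear section $\iota:V\to E^s$. For $x\in\R^d$, put $x'=f^{-n}x$ and $y(z)=h^{-1}(h(x')+\iota z)$. The change of variables formula gives
$$
\eta(\zeta(x)+L^nB)=\int_Be^{\psi_n(y(z))}\frac{J(f^ny(z))}{J(y(z))}\,d\eta(\zeta(x')+z).
$$
Let $x$ range over a bounded set. The forward orbits of $y(z)$ and $x'$ approach each other uniformly. So $\psi_n(y(z))=\psi_n(x')+o(n)$, and $J(f^ny(z))$ is bounded above and away from zero. The integral $\int_BJ(y(z))^{-1}d\eta(\zeta(x')+z)$ is unchanged when $x'$ is moved by a deck transformation, since $J$ and $\eta$ are multiplied by the same Jacobian. It too is therefore bounded above and away from zero. We conclude that
\begin{equation}\label{eq-width}
\log\eta(\zeta(x)+L^nB)=\psi_n(f^{-n}x)+o(n),
\end{equation}
uniformly for $x$ in bounded sets.

The left side does not change if $h(x)$ is replaced by $h(x)+v$ with $v\in F_L$. Average \eqref{eq-width} over $v$ in the unit ball of $F_L$, with normalized Lebesgue measure $dv$. Writing $\varphi=\psi\circ h^{-1}$, we get
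\begin{equation}\label{eq-average}
\psi_n(f^{-n}x)=\sum_{j=1}^n\int\varphi\big(L^{-j}(h(x)+v)\big)\,dv+o(n).
\end{equation}
As $j\to\infty$, these integrals converge to $\int\varphi\,dm$, uniformly in $x$. It suffices to check this for characters. A nonzero rational functional does not vanish on $F_L$, by irreducibility. Its composition with $L^{-j}|_{F_L}$ thus tends to infinity, and the Riemann--Lebesgue lemma applies.

So \eqref{eq-average} shows that $\psi_n/n$ converges uniformly to a constant, which must be $\int\psi\,dm=q\lambda$. By \eqref{eq-width}, $\eta(z+L^nB)=e^{nq\lambda+o(n)}$ uniformly for $z\in B$. On the other hand, Fubini's theorem gives
$$
\int_B\eta(z+L^nB)\,dz=\int_{L^nB}\eta(B+w)\,dw,
$$
and the right side is comparable to $|\det L|_V|^n$. This proves \eqref{eq-det}.

In both cases, $\lambda$ is the mean of a nonempty proper sublist of the negative exponents of $L$. These exponents are logarithms of algebraic numbers, so $e^\lambda$ is algebraic. Since $e^{-1}$ is transcendental, the last assertion follows.
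\end{proof}

\section{The Lyapunov spectra in dimension three}\label{sec-three}

\begin{proof}[Proof of Theorem \ref{thm-three}]
Let $f$ be a conservative Anosov diffeomorphism homotopic to $L$, and let $\xi=\lambda(f)$. If $\xi_2>\xi_3$, then $\xi$ belongs to the stated set by \eqref{eq-necessary}. If $\xi_2=\xi_3$, Theorem \ref{thm-rigid} gives $\xi_2\in\{\lambda_2,\lambda_3\}$. The case $\xi_2=\lambda_3<\lambda_2$ would give
$$
\xi_1=-2\lambda_3>-\lambda_2-\lambda_3=\lambda_1,
$$
contrary to \eqref{eq-necessary}. Hence $\xi=(-2\lambda_2,\lambda_2,\lambda_2)$.

Conversely, the simple vectors with $\xi_1<\lambda_1$ are realized by Theorem \ref{thm-flex}. Those with $\xi_1=\lambda_1$ are realized by Theorem \ref{thm-rel}, applied to $E=E^s$, $E'=E^u$ and the list $(\xi_2,\xi_3)$.

It remains to realize $(-2\lambda_2,\lambda_2,\lambda_2)$. If $\lambda_2=\lambda_3$, take $L$ itself. Otherwise the eigenvalues of $L$ are real. Let $E$ be the sum of the eigenlines corresponding to $\lambda_1$ and $\lambda_3$, and let $E'$ be the remaining eigenline. The list $(-2\lambda_2,\lambda_2)$ has sum $\lambda_1+\lambda_3$, and $-2\lambda_2<\lambda_1$. Theorem \ref{thm-rel} realizes this list along $E$, and the remaining exponent is $\lambda_2$.
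\end{proof}

\phantomsection
\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}

\bibitem{BB} A. Baraviera and C. Bonatti. Removing zero Lyapunov exponents. \emph{Ergodic Theory Dynam. Systems} 23 (2003), 1655--1670.

\bibitem{BKRH} J. Bochi, A. Katok and F. Rodriguez Hertz. Flexibility of Lyapunov exponents. \emph{Ergodic Theory Dynam. Systems} 42 (2022), 554--591.

\bibitem{BG} Yu. Brudnyi and M. Ganzburg. On an extremal problem for polynomials in $n$ variables. \emph{Math. USSR Izv.} 7 (1973), 345--356.

\bibitem{Burguet} D. Burguet. SRB measures for $C^\infty$ surface diffeomorphisms. \emph{Invent. Math.} 235 (2024), 1019--1062.

\bibitem{BCS} J. Buzzi, S. Crovisier and O. Sarig. Continuity properties of Lyapunov exponents for surface diffeomorphisms. \emph{Invent. Math.} 230 (2022), 767--849.

\bibitem{CS} P. Carrasco and R. Saghin. Extended flexibility of Lyapunov exponents for Anosov diffeomorphisms. \emph{Trans. Amer. Math. Soc.} 375 (2022), 3411--3449.

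\bibitem{CM} N. Chernov and R. Markarian. \emph{Chaotic Billiards}. American Mathematical Society, 2006.

\bibitem{FK} H. Furstenberg and Y. Kifer. Random matrix products and measures on projective spaces. \emph{Israel J. Math.} 46 (1983), 12--32.

\bibitem{GanShi} S. Gan and Y. Shi. Rigidity of center Lyapunov exponents and $su$-integrability. \emph{Comment. Math. Helv.} 95 (2020), 569--592.

\bibitem{Gehring} F. Gehring. Rings and quasiconformal mappings in space. \emph{Trans. Amer. Math. Soc.} 103 (1962), 353--393.

\bibitem{GogolevShi} A. Gogolev and Y. Shi. Joint integrability and spectral rigidity for Anosov diffeomorphisms. arXiv:2207.00704.

\bibitem{HPS} M. Hirsch, C. Pugh and M. Shub. \emph{Invariant Manifolds}. Lecture Notes in Math. 583, Springer, 1977.

\bibitem{HT} X. Hou and X. Tian. Analytic paths of ergodic measures with prescribed invariants. arXiv:2606.22861.

\bibitem{HJJ} H. Hu, M. Jiang and Y. Jiang. Infimum of the metric entropy of volume preserving Anosov systems. \emph{Discrete Contin. Dyn. Syst.} 37 (2017), 4767--4783.

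\bibitem{KS03} B. Kalinin and V. Sadovskaya. On local and global rigidity of quasi-conformal Anosov diffeomorphisms. \emph{J. Inst. Math. Jussieu} 2 (2003), 567--582.

\bibitem{KS17} B. Kalinin and V. Sadovskaya. Normal forms for non-uniform contractions. \emph{J. Mod. Dyn.} 11 (2017), 341--368.

\bibitem{KH} A. Katok and B. Hasselblatt. \emph{Introduction to the Modern Theory of Dynamical Systems}. Cambridge University Press, 1995.

\bibitem{KT} A. Kolmogorov and V. Tikhomirov. $\varepsilon$-entropy and $\varepsilon$-capacity of sets in function spaces. \emph{Uspekhi Mat. Nauk} 14 (1959), no. 2, 3--86.

\bibitem{Ledrappier} F. Ledrappier. Positivity of the exponent for stationary sequences of matrices. In \emph{Lyapunov Exponents}, Lecture Notes in Math. 1186, Springer, 1986, 56--73.

\bibitem{LT} W. Lin and X. Tian. Realizing prescribed entropy functions by smooth diffeomorphisms of closed manifolds of dimension at least three. arXiv:2608.15825.

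\bibitem{Manning} A. Manning. There are no new Anosov diffeomorphisms on tori. \emph{Amer. J. Math.} 96 (1974), 422--429.

\bibitem{MS} S. M\"uller and V. \v Sver\'ak. Convex integration with constraints and applications to phase transitions and partial differential equations. \emph{J. Eur. Math. Soc.} 1 (1999), 393--422.

\bibitem{Viana} M. Viana. Almost all cocycles over any hyperbolic system have nonvanishing Lyapunov exponents. \emph{Ann. of Math.} 167 (2008), 643--680.

\bibitem{Yomdin} Y. Yomdin. Volume growth and entropy. \emph{Israel J. Math.} 57 (1987), 285--300.

\bibitem{Zimmer} R. Zimmer. \emph{Ergodic Theory and Semisimple Groups}. Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
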